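# Near-Linear Time Approximation Algorithms for Node-Weighted Steiner Problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an undirected graph with nonnegative vertex weights, and suppose that some pairs among $k$ terminals are to be connected. The *node-weighted Steiner forest* problem asks for a lightest set of vertices that connects every pair. The fastest previous algorithms with a logarithmic approximation ratio take $\widetilde O(km)$ time on inputs of size $m$. We present a randomized algorithm with running time $\widetilde O(m)$ and approximation ratio $\ln k+O(\log\log k)$. The running time is optimal up to polylogarithmic factors, and the leading constant of the ratio is optimal unless $\mathsf{NP}\subseteq\mathsf{BPP}$.

The same bounds hold for the prize-collecting version, for which they also improve the best published polynomial-time ratio. The algorithm can be implemented in parallel with $\widetilde O(m)$ work and polylogarithmic depth.

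## 1. Introduction

**Problem statement.** Let $G=(V,E)$ be a simple undirected graph with weights $w:V\to\mathbb R_{\ge0}$. Let $\mathcal D$ be a set of *demands*. Each demand $e$ is a pair of distinct vertices and has a *penalty* $\pi(e)\in[0,\infty]$. The endpoints of the demands are the *terminals*. We write $n=|V|$ and $m=|V|+|E|+|\mathcal D|$, and $k\ge2$ for the number of terminals.

The *cost* of a set $X\subseteq V$ is $w(X)$ plus the penalties of the demands that are not connected in $G[X]$. The *node-weighted prize-collecting Steiner forest* problem asks for a set of minimum cost. We denote this minimum by $\mathrm{opt}$ and assume that it is finite. Infinite penalties give the *node-weighted Steiner forest* problem. If in addition all demands share an endpoint, we get the *node-weighted Steiner tree* problem. Edge weights can be modeled by subdividing the edges.

**Related work.** Klein and Ravi [KR95] gave a $2\ln k$-approximation for node-weighted Steiner trees and forests. Their algorithm repeatedly buys a *spider*, that is, a center vertex together with paths to several components, of least cost per component. Guha and Khuller [GK99] improved the ratio for trees to $(1.35+\varepsilon)\ln k$, and gave a simpler algorithm with ratio about $1.61\ln k$. For the prize-collecting forest problem, Bateni, Hajiaghayi and Liaghat [BHL13] obtained the ratio $2H_{2|\mathcal D|}$, where $H_i$ is the $i$th harmonic number.

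Set cover on $k-1$ elements is a special case of the tree problem. Hence, by the result of Dinur and Steurer [DS14], a ratio of $(1-\delta)\ln k$ is NP-hard to achieve for every fixed $\delta>0$.

For *edge* weights, near-linear time algorithms have long been known. Mehlhorn [Meh88] gave a $2$-approximation for trees, and Cole *et al.* [CHLP01] gave a $(2+\varepsilon)$-approximation for forests. See [CML24] for parallel and distributed versions. For vertex weights, Koutsoutis *et al.* [KLLY26] recently gave an $O(\log n)$-approximation running in $\widetilde O(km)$ time. As they note, this matches the fastest known algorithm, that of [BHL13]. With many terminals this is quadratic time. We are not aware of an earlier near-linear time algorithm with a logarithmic ratio, even for trees.

The difficulty is that choosing spiders is a facility location problem whose table of connection costs has $nk$ entries. These costs violate the triangle inequality, because a center is paid for once however many paths meet there. Thus fast algorithms for metric facility location in graphs, such as Thorup's [Tho05], do not apply.

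**Model of computation.** We use the real RAM, and assume that evaluating $\exp$ and drawing uniform and exponential random variables take constant time. The notation $\widetilde O(\cdot)$ hides factors polylogarithmic in $n$. *With high probability* means with probability at least $1-n^{-c}$, for any desired constant $c$.

**Our results.** We compute a $\bigl((1+\varepsilon)\ln k+O(\log\frac1\varepsilon)\bigr)$-approximation for the prize-collecting problem using $O(\varepsilon^{-4}\log^4n)$ single-source shortest path computations (Theorem 4.4). Taking $\varepsilon\approx1/\ln k$ gives the bounds in the abstract (Corollary 4.5). The algorithm maintains clusters of terminals and a geometrically increasing price $p$. At each price it performs merges that cost about $p$ each on average.

**(A) A sharp bound on the clusters left over.** If no spider on a set of clusters is worth buying at price $p$, we call the set *sparse*. The arguments of [KR95, BHL13] bound the size of such a set by $O(\mathrm{opt}/p)$, and lose a factor of two. In Section 2 we show that each part of the optimal solution causes this loss only over a range of prices of ratio $1/\varepsilon$. After summing over all prices, the loss becomes an additive term.

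**(B) Buying spiders in batches.** In Section 3 we reach a sparse set without building the distance table. One shortest path computation with exponentially distributed starting times tests all possible centers at once. This is a variant of Cohen's estimator [Coh97, CK07], with starting times as in [MPX13].

We then buy a prefix of a random sequence of the centers that pass the test. This is the adaptive sequencing technique [KUW88, BRS19, BBS20, CDK21]; see also [BPT11] for parallel set cover. We adapt it so that progress is counted in merges and only approximate distances are needed. Sampled weights and batched updates have also been combined by Agarwal *et al.* [AHRS24], to solve an implicitly given geometric covering problem in polylogarithmically many rounds.

**(C) Penalties.** In Section 4, penalties serve as budgets, as in the primal-dual method of Goemans and Williamson [GW95]. We inflate the budgets by a factor of $\ln k$. The penalties that the algorithm pays then do not affect the leading constant.

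**(D) A parallel algorithm.** Approximate shortest paths in undirected edge-weighted graphs suffice for all of the above. This gives near-linear work and polylogarithmic depth (Theorem 5.2).

**Paper organization.** Section 2 bounds the size of sparse families. Section 3 describes the merging procedure for one price, and Section 4 gives the full algorithm. The shortest path primitive is implemented in Section 5. Section 6 lists some open questions.

## 2. Sparse families of clusters

We attach a new leaf of weight zero to each terminal and move its demands to that leaf. This does not change $\mathrm{opt}$ or $k$. So from now on, *every terminal has weight zero and degree one*. We fix $\varepsilon\in(0,1/20]$ with $1/\varepsilon=O(\log n)$.

The *length* of a walk $u_0,u_1,\dots,u_j$ is $w(u_1)+\dots+w(u_{j-1})$, so the two ends are not counted. Let $d(u,v)$ be the least length of a walk from $u$ to $v$, with $d(v,v)=0$. A *cluster* is a nonempty set $C$ of terminals, and $d(v,C)=\min_{z\in C}d(v,z)$. A *family* always consists of disjoint clusters. We write $a_+=\max(a,0)$.

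**Definition 2.1.** The *load* of a vertex $v$ at radius $r$, with respect to a family $\mathcal U$, is
$$\lambda_r(v,\mathcal U)=\sum_{C\in\mathcal U}\bigl(r-d(v,C)\bigr)_+ .$$
For $p>0$, the family is *$p$-sparse* if $\lambda_p(v,\mathcal U)\le(1+\varepsilon)^3\bigl(w(v)+p\bigr)$ for all $v\in V$. A set of terminals is $p$-sparse if its singletons form a $p$-sparse family.

To interpret the load, note that a spider with center $v$ that joins clusters $C_1,\dots,C_j$ performs $j-1$ merges. Its cost is $w(v)+\sum_i d(v,C_i)$. Some such spider costs less than $p$ per merge exactly when $\lambda_p(v,\mathcal U)>w(v)+p$.

Loads can only decrease when clusters are deleted or shrunk. In particular, choosing at most one terminal from each cluster of a $p$-sparse family gives a $p$-sparse set.

### 2.1. A bound for one price

Let $T$ be a tree in $G$, rooted at a nonterminal. Terminals then have no children in $T$. Let $H(v)$ be the largest weight of a downward path starting at $v$, counting all of its vertices. If $v$ has at least two children, let $h(v)=w(v)+H(u)$, where $u$ is the child with the second largest value of $H$. Otherwise let $h(v)=0$.

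The quantity $w(v)+\sum_{u\text{ child of }v}H(u)-H(v)$ is the sum of $H$ over all children of $v$ except a largest one. Summed over $v$, it telescopes to at most $w(T)$. Hence
$$\sum_{v\in T}h(v)\le2w(T).\tag{2.1}$$

**Lemma 2.2.** *If $Z$ is a nonempty $p$-sparse set of terminals of $T$, then*
$$(1-7\varepsilon)\,p\,(|Z|-1)\le w(T)+\sum_{v\in T:\ h(v)\ge\varepsilon p}\min\bigl(p,h(v)\bigr).$$

*Proof.* Mark the vertices of $Z$ and all their ancestors. For a marked vertex $v$, let $x(v)$ be the least weight of a downward path from $v$ to $Z$, counting all of its vertices. Let $\bar x(v)=\min(p,x(v))$. If $u_1,\dots,u_j$ are the marked children of $v$, put
$$y(v)=w(v)+\sum_{i=1}^j\bar x(u_i)-\bar x(v).$$
For $v\in Z$ we have $y(v)=0$. For any other marked $v$ we have $x(v)=w(v)+\min_i x(u_i)$, and so $y(v)\ge0$. By telescoping, $\sum_v y(v)\le w(T)$.

Call $v$ *branching* if $j\ge2$. The subtree of each $u_i$ contains a terminal $z_i\in Z$ with $d(v,z_i)\le x(u_i)$, and these terminals are distinct. With $\gamma=(1+\varepsilon)^3$, sparsity at $v$ gives
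$$jp-\sum_{i=1}^j\bar x(u_i)\le\gamma\bigl(w(v)+p\bigr),\qquad\text{and hence}\qquad (j-\gamma)\,p\le\gamma\bigl(y(v)+\bar x(v)\bigr).$$
For $j\ge2$ we have $j-\gamma\ge(2-\gamma)(j-1)$. Also $(2-\gamma)/\gamma\ge1-6\varepsilon$, and $x(v)\le w(v)+\min_iH(u_i)\le h(v)$. Thus every branching vertex satisfies
$$(1-6\varepsilon)\,p\,(j-1)\le y(v)+\min\bigl(p,h(v)\bigr).$$

Now sum over the branching vertices. The marked subtree has $|Z|$ leaves, so the numbers $j-1$ add up to $|Z|-1$. In particular, there are at most $|Z|-1$ branching vertices. The terms $\min(p,h(v))$ with $h(v)<\varepsilon p$ therefore contribute at most $\varepsilon p(|Z|-1)$, and the claim follows. ∎

### 2.2. Summing over all prices

The function $h$ depends on neither $Z$ nor $p$. We can therefore add up the bound over many prices, even if the sparse sets are unrelated to each other.

**Lemma 2.3.** *Let $p_1>0$ and $p_i=(1+\varepsilon)^{i-1}p_1$. For $i\ge1$, let $Z_i$ be a $p_i$-sparse set of terminals of $T$, which is empty if $p_i\ge w(T)$. Then*
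$$\sum_{i\ge1}\varepsilon p_i|Z_i|\le\frac{1+\varepsilon}{1-7\varepsilon}\Bigl(\ln k+2\ln\frac1\varepsilon+4\Bigr)w(T).$$

*Proof.* Let $W=w(T)$, and consider the nonincreasing function
$$\psi(p)=\mathbf 1[p\le W]\Bigl(1+\min\Bigl(k,\frac Wp\Bigr)\Bigr)+\sum_{v\in T}\mathbf 1\Bigl[p\le\frac{h(v)}\varepsilon\Bigr]\min\Bigl(1,\frac{h(v)}p\Bigr).$$
By Lemma 2.2 and $|Z_i|\le k$, we have $(1-7\varepsilon)|Z_i|\le\psi(p_i)$. Put $p_0=p_1/(1+\varepsilon)$. Since $\varepsilon p_i=(1+\varepsilon)(p_i-p_{i-1})$, monotonicity gives $\sum_i\varepsilon p_i\psi(p_i)\le(1+\varepsilon)\int_0^\infty\psi(p)\,dp$. Finally,
$$\int_0^\infty\psi(p)\,dp=(2+\ln k)\,W+\Bigl(1+\ln\frac1\varepsilon\Bigr)\sum_{v\in T}h(v),$$
and Eq. (2.1) completes the proof. ∎

## 3. Merging clusters in batches

In this section we are given a family $\mathcal A$ and a price $p$. We *buy* vertices, and we unite clusters only when the bought vertices connect them. Uniting $j$ clusters counts as $j-1$ *merges*. The goal is to pay about $p$ per merge and to leave a $p$-sparse family of untouched clusters. We write
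$$p'=(1+\varepsilon)p,\qquad p''=(1+\varepsilon)^2p,\qquad\beta=(1+8\varepsilon)(1+\varepsilon)^2 .$$
Distances are accessed only through the following operation.

**Definition 3.1.** The operation $\mathtt{reach}$ takes a set $S\subseteq V$ of *sources*, *offsets* $\tau:S\to\mathbb R_{\ge0}$, and a *radius* $r>0$. Let $\ell^*(v)=\min_{s\in S}\bigl(\tau(s)+d(s,v)\bigr)$. The operation declares some vertices *reached*. For each reached $v$ it provides a source $\mathrm{src}(v)$, a walk $P(v)$ from $\mathrm{src}(v)$ to $v$, and a label $\ell(v)$, such that:

1. $\tau(\mathrm{src}(v))+\mathrm{length}(P(v))\le\ell(v)\le(1+\varepsilon)r$ for every reached $v$.
2. If $\ell^*(v)\le r$, then $v$ is reached and $\ell(v)\le\ell^*(v)+\varepsilon r$.

The walks are stored implicitly. A call takes $O(m+n\log n)$ time, and the union of any given set of its walks can be listed in $O(n)$ time; see Lemma 5.1. Offsets are zero unless specified.

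### 3.1. Merging nearby clusters

**Lemma 3.2.** *With $O(\log k)$ calls to $\mathtt{reach}$, one can find $\mathcal U\subseteq\mathcal A$ and perform $M\ge|\mathcal A\setminus\mathcal U|/2$ merges among the clusters of $\mathcal A\setminus\mathcal U$, buying weight at most $p'M$. Moreover, $d(z,C')>p$ whenever $z\in C\in\mathcal U$ and $C'\in\mathcal A\setminus\{C\}$.*

*Proof.* Number the clusters in binary. For each bit position and each $b\in\{0,1\}$, call $\mathtt{reach}$ with radius $p$ from all terminals of the clusters having bit $b$ in that position. A cluster with the opposite bit that contains a reached terminal obtains a walk of length at most $p'$ to another cluster. Any two numbers differ in some position, so every cluster within distance $p$ of another cluster obtains such a walk.

Keep one walk for each cluster that has one, and view these walks as the edges of a graph on $\mathcal A$. Buy the walks of a spanning forest of this graph, and unite each component. Each walk has weight at most $p'$, since its ends are terminals. Let $\mathcal U$ consist of the isolated clusters. ∎

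### 3.2. Estimating the loads

Let $f(v)=w(v)+p''$. With respect to a family $\mathcal U$, a vertex $v$ is

- *light* if $\lambda_{p'}(v,\mathcal U)<f(v)$, and
- *violating* if $\lambda_p(v,\mathcal U)>(1+\varepsilon)f(v)$.

If no vertex is violating, then $\mathcal U$ is $p$-sparse. As clusters are deleted from $\mathcal U$, light vertices stay light and nonviolating vertices stay nonviolating.

In the next two lemmas, $Y$ is a nonempty set of vertices, and $\varphi$ is a number such that $\varphi\le f(v)<2\varphi$ for all $v\in Y$.

**Lemma 3.3.** *With $O(\varepsilon^{-2}\log n)$ calls to $\mathtt{reach}$, one can compute a subset of $Y$ that, with high probability, contains every violating vertex of $Y$ and no light vertex.*

*Proof.* For each $C\in\mathcal U$, draw an independent exponential random variable $\tau_C$ with mean $\varphi$. Call $\mathtt{reach}$ with radius $p$, making each terminal of $C$ a source with offset $\tau_C$. For every $v$ and $r$,
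$$\Pr[\ell^*(v)>r]=\prod_{C\in\mathcal U}\Pr\bigl[\tau_C>r-d(v,C)\bigr]=\exp\bigl(-\lambda_r(v,\mathcal U)/\varphi\bigr).$$
The vertex $v$ is reached if $\ell^*(v)\le p$, and only if $\ell^*(v)\le p'$. So the probability $q(v)$ that it is not reached satisfies
$$\exp\bigl(-\lambda_{p'}(v,\mathcal U)/\varphi\bigr)\le q(v)\le\exp\bigl(-\lambda_p(v,\mathcal U)/\varphi\bigr).$$

Let $a=f(v)/\varphi\in[1,2)$. If $v$ is light, then $q(v)>e^{-a}$. If $v$ is violating, then $q(v)<e^{-(1+\varepsilon)a}$. These two thresholds differ by at least $e^{-2}(1-e^{-\varepsilon})\ge\varepsilon/15$.

Repeat the experiment $O(\varepsilon^{-2}\log n)$ times. Keep $v$ if the fraction of trials in which it is not reached is below the midpoint of its two thresholds. Hoeffding's inequality and a union bound over $Y$ give the claim. ∎

### 3.3. Buying a batch of spiders

**Lemma 3.4.** *With $O(\log n)$ calls to $\mathtt{reach}$, one can delete some number $N\ge0$ of clusters from $\mathcal U$ and perform $M\ge N/3$ merges among them, buying weight at most $\beta pM$. With probability at least $1/2$, at least $(\varepsilon/2)|Y|$ vertices of $Y$ are light with respect to the remaining family.*

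*Proof.* Let $L=|Y|$, and draw $v_1,\dots,v_L$ independently and uniformly from $Y$.

*The procedure.* To *evaluate* an index $t\ge1$, call $\mathtt{reach}$ from $\{v_1,\dots,v_t\}$ with radius $p'$. A cluster $C\in\mathcal U$ is *covered* if it has a reached terminal. In that case let $\ell(C)\le p''$ be the smallest label of such a terminal. Let $N_t$ be the number of covered clusters, and let
$$B_t=\sum_{j=1}^tw(v_j)+\sum_{C\text{ covered}}\ell(C).$$
Put $N_0=B_0=0$. Call $t$ *acceptable* if
$$N_t\ge3t/2\qquad\text{and}\qquad B_t\le(1+8\varepsilon)\,p''\,(N_t-t).$$

The index $0$ is acceptable. If $L$ is acceptable, choose $t=L$. Otherwise, bisect an interval whose left end is acceptable and whose right end is not, starting from $[0,L]$. After $O(\log n)$ evaluations we find an acceptable $t$ such that $t+1$ is not acceptable. No monotonicity is needed for this.

For the chosen $t$, buy the walk defining $\ell(C)$ for each covered cluster $C$. Unite the covered clusters whose walks have the same source, and delete all covered clusters from $\mathcal U$. There are at most $t$ sources, so $M\ge N_t-t\ge N_t/3$. The weight bought is at most $B_t\le\beta pM$. This proves the first assertion.

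*A sufficient condition for acceptability.* Let $\mathcal U_j$ consist of the clusters of the initial family that are at distance more than $p'$ from each of $v_1,\dots,v_j$. Thus $\mathcal U_0$ is the initial family. Call an index $j$ *wasted* if $v_j$ is light with respect to $\mathcal U_{j-1}$. We claim that $t$ is acceptable if at most $\varepsilon t$ of the indices $1,\dots,t$ are wasted.

Only the clusters of $\mathcal U_{j-1}\setminus\mathcal U_j$ contribute to $\lambda_{p'}(v_j,\mathcal U_{j-1})$. For $j\le t$, every such cluster $C$ is covered, and $\ell(C)\le d(v_j,C)+\varepsilon p'$. Its contribution is therefore at most $p''-\ell(C)$. Since $p''-\ell(C)\ge0$ for all covered clusters, we get
$$\sum_{j=1}^t\lambda_{p'}(v_j,\mathcal U_{j-1})\le p''N_t-\sum_{C\text{ covered}}\ell(C).$$
Consequently,
$$B_t\le p''(N_t-t)+\sum_{j=1}^t\Bigl(f(v_j)-\lambda_{p'}(v_j,\mathcal U_{j-1})\Bigr)\le p''(N_t-t)+2\varepsilon\varphi t.\tag{3.1}$$

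If $j$ is not wasted, then $\lambda_{p'}(v_j,\mathcal U_{j-1})\ge f(v_j)\ge\max(p'',\varphi)$. Each cluster contributes at most $p'<p''$, so $|\mathcal U_{j-1}\setminus\mathcal U_j|\ge\max(2,\varphi/p')$. At least $3t/4$ of the indices are not wasted. Hence
$$N_t\ge3t/2\qquad\text{and}\qquad\varphi t\le\tfrac43p'N_t\le4p'(N_t-t).$$
Substituting into Eq. (3.1) proves the claim.

*Progress.* Let $\sigma$ be the least $j\in\{0,\dots,L\}$ such that at least $\varepsilon L/2$ vertices of $Y$ are light with respect to $\mathcal U_j$. Put $\sigma=\infty$ if there is no such $j$. Let $I_j$ be the indicator of the event that $j\le\sigma$ and $j$ is wasted.

The event $j\le\sigma$ is determined by $v_1,\dots,v_{j-1}$, and $\Pr[I_j=1\mid v_1,\dots,v_{j-1}]\le\varepsilon/2$. We can thus couple the $I_j$ with independent Bernoulli variables $\xi_j\ge I_j$ of mean $\varepsilon/2$. The averages $(\xi_1+\dots+\xi_t)/t$ form a nonnegative reverse martingale. By Doob's maximal inequality, the probability that one of them exceeds $\varepsilon$ is at most $1/2$. So with probability at least $1/2$,
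$$I_1+\dots+I_t\le\varepsilon t\qquad\text{for all }t\le L.$$
Assume that this holds.

We first check that $\sigma\le L$. The vertex $v_j$ has load zero at radius $p'$ with respect to $\mathcal U_j$. So the vertices at nonwasted indices are distinct, and they are all light with respect to $\mathcal U_L$. If $\sigma=\infty$, there are at least $(1-\varepsilon)L\ge\varepsilon L/2$ of them, which is a contradiction.

By the claim, every index up to $\sigma$ is acceptable. The chosen $t$ either equals $L$ or is followed by an unacceptable index, so $t\ge\sigma$. The remaining family is contained in $\mathcal U_t\subseteq\mathcal U_\sigma$, and the second assertion follows. ∎

### 3.4. Putting it together

The procedure $\mathtt{merge}(\mathcal A,p)$ first obtains $\mathcal U$ from Lemma 3.2. It then handles the values $\varphi=2^jp''$, for $j=0,\dots,\lfloor\log_2k\rfloor$, one after another. For each value it sets $Y=\{v\in V:\varphi\le f(v)<2\varphi\}$ and repeats the following two steps, stopping as soon as $Y$ is empty or after $c\,\varepsilon^{-1}\log n$ iterations, for a large constant $c$:

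(I) Replace $Y$ by the subset computed by Lemma 3.3.

(II) Apply Lemma 3.4 to $Y$ and $\mathcal U$.

Finally, it returns $\mathcal U$.

**Theorem 3.5.** *The procedure $\mathtt{merge}(\mathcal A,p)$ makes $O(\varepsilon^{-3}\log^3n)$ calls to $\mathtt{reach}$, and spends $O(m)$ further time per call. If it performs $M$ merges and returns $\mathcal U\subseteq\mathcal A$, then:*

*(a) No cluster of $\mathcal U$ takes part in a merge, and $M\ge|\mathcal A\setminus\mathcal U|/3$.*

*(b) The weight bought is at most $\beta pM$.*

*(c) We have $d(z,C')>p$ whenever $z\in C\in\mathcal U$ and $C'\in\mathcal A\setminus\{C\}$.*

*(d) With high probability, $\mathcal U$ is $p$-sparse.*

*Proof.* The number of calls and properties (a)–(c) follow directly from Lemmas 3.2–3.4. We prove (d).

A vertex that lies in none of the initial sets $Y$ has $f(v)>kp\ge\lambda_p(v,\mathcal U)$, so it is not violating.

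Now fix $\varphi$. Conditioned on the past, each application of Lemma 3.4 achieves its second assertion with probability at least $1/2$. When it does, the next step (I), if correct, reduces $|Y|$ to at most $(1-\varepsilon/2)|Y|$. With high probability all executions of step (I) are correct, and so, by the Chernoff bound, $Y$ becomes empty within the allowed number of iterations. Every vertex is nonviolating when it leaves $Y$, and it remains so afterwards. ∎

## 4. Multi-round algorithm

**The initial price.** Consider the numbers $\theta\ge0$ such that the vertices of weight at most $\theta$ connect every demand of penalty more than $\theta$. Let $\theta$ be the smallest such number. It is zero, a weight, or a finite penalty, so binary search finds it with $O(\log n)$ connectivity computations. The largest single weight or penalty paid by an optimal solution has the required property. Hence
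$$\theta\le\mathrm{opt}\le m\theta.$$
If $\theta=0$, we return the vertices of weight zero. Otherwise we set $p_i=(1+\varepsilon)^{i-1}\theta/k$.

**The algorithm.** We maintain the set $X$ of bought vertices and a partition of the terminals into clusters, each of which is connected in $G[X]$. Initially $X$ is the set of terminals and all clusters are singletons.

Demands may be *dropped* during the execution. A demand is *pending* if it has not been dropped and its endpoints lie in different clusters. A cluster is *active* if it contains an endpoint of a pending demand. Each demand $e$ has two *accounts*, one at each endpoint, and each starts with balance $\pi(e)(\ln k)/2$.

Round $i$ has three steps:

(I) Let $\mathcal A_i$ be the family of active clusters, and compute $\mathcal U_i=\mathtt{merge}(\mathcal A_i,p_i)$.

(II) Every cluster that is now active owes a *rent* of $\varepsilon p_i$. It withdraws the rent, in any order, from the accounts that pending demands hold at its terminals. If these accounts hold too little, it empties all of them. A cluster that pays its rent in full is *solvent*.

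(III) Drop every pending demand that has an empty account.

The algorithm returns $X$ after $\zeta=\lceil c'\varepsilon^{-1}\log n\rceil$ rounds, for a large constant $c'$. If all penalties are infinite, steps (II) and (III) have no effect.

**Analysis.** We assume that every $\mathcal U_i$ is $p_i$-sparse, which holds with high probability. Let $a_0=k$. For $i\ge1$, let $a_i$ be the number of solvent clusters in round $i$, and let $c_i$ be the number of them that belong to $\mathcal U_i$. Let $M_i$ be the number of merges in round $i$.

An active cluster that is not solvent loses all its pending demands in step (III), and inactive clusters stay inactive. Therefore $|\mathcal A_i|\le a_{i-1}$.

We measure the cost by the total rent of the solvent clusters,
$$R=\sum_{i=1}^\zeta\varepsilon p_ia_i .$$
Since $p_1a_0=\theta$, shifting the index gives
$$\sum_{i=1}^\zeta\varepsilon p_ia_{i-1}\le\varepsilon\theta+(1+\varepsilon)R.\tag{4.1}$$

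**Lemma 4.1.** *The weight of $X$ plus the penalties of the dropped demands is at most $(\beta+3/\ln k)(\theta+R)$.*

*Proof.* We have $a_i\le|\mathcal A_i|-M_i$, and so $M_i\le a_{i-1}-a_i$. By Theorem 3.5(b) and summation by parts,
$$w(X)\le\beta\sum_{i=1}^\zeta p_i(a_{i-1}-a_i)\le\beta(\theta+R).$$
At most $a_{i-1}$ clusters owe rent in round $i$, so Eq. (4.1) bounds the total amount withdrawn. A demand $e$ is dropped only after $\pi(e)(\ln k)/2$ has been withdrawn from one of its accounts. The dropped penalties thus sum to at most $2(1+\varepsilon)(\theta+R)/\ln k$. ∎

**Lemma 4.2.** *For every $i\ge1$ we have $a_i\le\frac23a_{i-1}+\frac13c_i$. Consequently,*
$$(1-2\varepsilon)R\le2\varepsilon\theta+\sum_{i=1}^\zeta\varepsilon p_ic_i .$$

*Proof.* By Theorem 3.5(a), the clusters of $\mathcal A_i\setminus\mathcal U_i$ are united into at most $\frac23|\mathcal A_i\setminus\mathcal U_i|\le\frac23(a_{i-1}-c_i)$ clusters. Exactly $c_i$ other clusters are solvent. This gives the first inequality. For the second, multiply the first by $3\varepsilon p_i$, sum over $i$, and apply Eq. (4.1). ∎

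**Lemma 4.3.** *We have*
$$\sum_{i=1}^\zeta\varepsilon p_ic_i\le\frac{1+\varepsilon}{1-7\varepsilon}\Bigl(\ln k+2\ln\frac1\varepsilon+4\Bigr)\mathrm{opt}.$$
*Moreover, $c_i=0$ if $p_i>\varepsilon^{-1}\mathrm{opt}\ln k$.*

*Proof.* Fix an optimal solution $X^*$ and a spanning forest of $G[X^*]$. Call a demand *served* if $X^*$ connects it. Let $\Pi^*$ be the total penalty of the unserved demands, so that $\mathrm{opt}=w(X^*)+\Pi^*$. We split the solvent clusters of $\mathcal U_i$ into two types.

A cluster is of the *first type* if it contains an endpoint $z$ of a served demand $\{z,z'\}$ that is pending at the start of round $i$. Choose one such $z$ in each cluster of this type. The terminal $z'$ lies in a different cluster of $\mathcal A_i$, so $d(z,z')>p_i$ by Theorem 3.5(c). Hence the tree of the forest that contains $z$ and $z'$ has weight more than $p_i$.

For a tree $T$ of positive weight, let $Z_{T,i}$ be the set of terminals of $T$ chosen in round $i$. This set is $p_i$-sparse, and it is empty if $p_i\ge w(T)$. We apply Lemma 2.3 to each such tree. It follows that the rents of the first type, over all rounds, sum to at most
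$$\frac{1+\varepsilon}{1-7\varepsilon}\Bigl(\ln k+2\ln\frac1\varepsilon+4\Bigr)w(X^*).$$

The remaining solvent clusters of $\mathcal U_i$ are of the *second type*. Each pays its whole rent $\varepsilon p_i$ from accounts of unserved demands. These accounts initially hold $\Pi^*\ln k$ in total, and this bounds the rents of the second type over all rounds. Adding the two bounds proves the inequality.

Finally, suppose that $p_i>\varepsilon^{-1}\mathrm{opt}\ln k$. Then $p_i>w(X^*)$ and $\varepsilon p_i>\Pi^*\ln k$, so neither type can occur. ∎

**Theorem 4.4.** *Let $\varepsilon\in(0,1/2]$. Given an instance of node-weighted prize-collecting Steiner forest with $n$ vertices, $k$ terminals and size $m$, one can compute in*
$$O\bigl(\varepsilon^{-4}(m+n\log n)\log^4n\bigr)$$
*time a solution whose cost, with high probability, is at most*
$$\Bigl((1+\varepsilon)\ln k+O\Bigl(\log\frac1\varepsilon\Bigr)\Bigr)\mathrm{opt}.$$

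*Proof.* First let $\varepsilon$ be as in Section 2. We have $p_1\ge\mathrm{opt}/(km)$ and $m=O(n^2)$. By Lemma 4.3, $c_i=0$ in all rounds after the first $O(\varepsilon^{-1}\log n)$. By Lemma 4.2, $a_i=0$ after $O(\log k)$ further rounds. So no demand is pending at the end, and every demand is either connected in $G[X]$ or dropped.

Lemmas 4.2 and 4.3, together with $\theta\le\mathrm{opt}$, give
$$\theta+R\le\Bigl((1+O(\varepsilon))\ln k+O\Bigl(\log\frac1\varepsilon\Bigr)\Bigr)\mathrm{opt}.$$
Since $\beta=1+O(\varepsilon)$ and $\ln k\ge\ln2$, Lemma 4.1 gives a bound of the same form for the cost of $X$.

By Theorem 3.5, the $\zeta$ rounds make $O(\varepsilon^{-4}\log^4n)$ calls to $\mathtt{reach}$. The remaining work, including steps (II) and (III), is $O(m)$ per call and per round. Lemma 5.1 then gives the running time.

For an arbitrary $\varepsilon\in(0,1/2]$, run the algorithm with the parameter $\max(\varepsilon,1/\ln k)$ divided by a sufficiently large constant. ∎

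Choosing $\varepsilon=1/(2+\ln k)$ gives the following.

**Corollary 4.5.** *For $k\ge3$, the node-weighted Steiner tree, Steiner forest, and prize-collecting Steiner forest problems can be approximated within a factor of $\ln k+O(\log\log k)$, with high probability, in $O(m\log^9n)$ time.*

## 5. Implementing the shortest path primitive

An *$\alpha$-approximate shortest path tree* from a root $\rho$ spans the component of $\rho$, and each of its root paths is at most $\alpha$ times as long as a shortest path with the same ends.

**Lemma 5.1.** *A call to $\mathtt{reach}$ reduces, in $O(m)$ time, to computing one $(1+\varepsilon/4)$-approximate shortest path tree in an undirected graph with $n+1$ vertices, $O(m)$ edges, and positive integer edge lengths that are $O(n/\varepsilon)$. In particular, a call takes $O(m+n\log n)$ time. The union of any given set of its walks can be listed in $O(n)$ time.*

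*Proof.* We build a graph $G'$ on $V\cup\{\rho\}$. Each edge $uv\in E$ gets length $(w(u)+w(v))/2$. For each source $s$ and each neighbor $u$ of $s$, we add an edge $\rho u$ of length $\tau(s)+w(u)/2$, tagged with $s$. Among parallel edges we keep the shortest. A path $\rho,u_1,\dots,u_j$ whose first edge is tagged with $s$ then has length
$$\tau(s)+w(u_1)+\dots+w(u_j)-w(u_j)/2.\tag{5.1}$$

Delete the edges longer than $r$, and round the other lengths up to positive multiples of $\eta=\varepsilon r/(4n)$. In units of $\eta$, they are integers of size $O(n/\varepsilon)$. Compute the approximate tree from $\rho$, and let $\Delta(u)$ be the rounded length of the tree path to $u$.

For each $v\in V$, let $\ell(v)$ be the least of the following candidates:

- $\tau(v)$, if $v$ is a source, with the trivial walk.
- $\tau(s)$, for a source $s$ adjacent to $v$ in $G$, with the walk $s,v$.
- $\Delta(u)+w(u)/2$, for a vertex $u$ of the tree that is adjacent to $v$ in $G$. The walk is the tree path to $u$, with $\rho$ replaced by the tag of its first edge, followed by $v$.

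We declare $v$ reached if $\ell(v)\le(1+\varepsilon)r$. Property 1 of Definition 3.1 follows from Eq. (5.1).

For property 2, suppose that $\ell^*(v)\le r$ is attained by the path $s,u_1,\dots,u_j,v$. Paths without interior vertices are handled by the first two kinds of candidates, so let $j\ge1$. Before rounding, the path $\rho,u_1,\dots,u_j$ has length at most $\ell^*(v)-w(u_j)/2\le r$. So none of its edges is deleted, and rounding adds at most $n\eta=\varepsilon r/4$. Hence
$$\ell(v)\le\Bigl(1+\frac\varepsilon4\Bigr)\Bigl(\ell^*(v)-\frac{w(u_j)}2+\frac{\varepsilon r}4\Bigr)+\frac{w(u_j)}2\le\ell^*(v)+\varepsilon r.$$

Dijkstra's algorithm with Fibonacci heaps [FT87] gives the running time. Listing a union of walks amounts to listing their ends and the ancestors of a set of tree vertices. ∎

**The parallel version.** Rozhoň *et al.* [RGH+22, Theorem 1.1] give a deterministic PRAM algorithm that computes a $(1+\varepsilon)$-approximate shortest path tree in an undirected graph, with polynomially bounded nonnegative lengths, in $\widetilde O(\varepsilon^{-2}m)$ work and $\widetilde O(1)$ depth. Lemma 5.1 produces graphs of this kind.

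Every other step of our algorithm consists of sorting, prefix sums, connected components and spanning forests, or ancestor computations in a tree. Each of these takes $\widetilde O(m)$ work and polylogarithmic depth [JaJ92]. In particular, different clusters draw on different accounts, so all rents of a round can be withdrawn simultaneously using prefix sums. The algorithm of Corollary 4.5 performs polylogarithmically many such steps, and we obtain the following.

**Theorem 5.2.** *The approximation of Corollary 4.5 can be computed on a randomized PRAM with $\widetilde O(m)$ work and polylogarithmic depth.*

## 6. Conclusions

The node-weighted Steiner tree, Steiner forest, and prize-collecting Steiner forest problems can be approximated with the optimal leading constant using polylogarithmically many shortest path computations. We have not tried to minimize the logarithmic factors.

Two questions remain. The first is whether near-linear time can be achieved deterministically, since both the load estimates and the choice of a batch use randomness. The second is whether it can be achieved for the Lagrangian-multiplier-preserving guarantee of Könemann, Sadeghian and Sanità [KSS13] for prize-collecting trees. That guarantee is used for the quota and budgeted problems, and our treatment of penalties does not provide it.
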